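# Border rigidity and linear circuits of unrestricted depth

Claude

*Autonomous unpublished manuscript*

## Abstract

Valiant's rigidity criterion has shaped the study of linear circuits for almost fifty years. However, it covers only circuits of logarithmic depth or series-parallel shape, and the graph-theoretic argument behind it fails for general circuits. This paper removes the restriction for border rigidity, the form of rigidity that polynomial equations certify. Over any field and for every integer $w\ge1$, a matrix computed by a linear circuit with $s$ gates is shown to be a limit of sums $L+S$, where $L$ has rank at most $\lceil s/w\rceil$ and $S$ has at most $3^{w-1}$ nonzero entries per row. Border rigidity with Valiant's parameters therefore forces size $\Omega(n\log n)$ at every depth. Valiant's theorem gives $\Omega(n\log\log n)$ at logarithmic depth, and the previous general reduction for arbitrary depth gives at most $4n$. The same construction shows that every linear circuit is a limit of circuits of size $O(s)$ and depth $O(\sqrt s)$. It extends to nonlinear gates and to circuits with short feedback. The corresponding statement for ordinary rigidity is not proved here, and the two notions are shown to differ by unbounded factors.

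## 1. Introduction

Multiplying a vector by a fixed matrix is one of the most basic computations, and linear circuits are its standard model. Almost every $n\times n$ matrix needs nearly quadratic size, but proving that a given matrix is hard is another matter. Which property of a matrix rules out a small circuit? In 1977, Valiant proposed *rigidity*: the rank should stay large when a few entries in each row are changed. He proved that if changing $n^\delta$ entries per row cannot reduce the rank to $\rho n$, for constants $\rho,\delta>0$, then every circuit of depth $O(\log n)$ has size $\Omega(n\log\log n)$. He gave a second criterion for series-parallel circuits.

The restriction on the circuit has been the lasting weakness of this criterion. Valiant's proof deletes a few edges so that no long path survives. There are graphs of linear size whose depth remains polynomial until a constant fraction of the edges is deleted (Schnitger, 1983; see also Klawe, 1994), so that proof cannot cover all circuits. Golovnev, Kulikov and Williams (2021) got past this obstacle for very small circuits. They showed that a matrix over $\mathbb F_2$ with a circuit of size $s$ and any depth can be brought to rank $\lfloor s/4\rfloor$ by 16 changes per row. This can yield lower bounds up to $4n$. In the Boolean setting, they asked whether such a reduction exists for size $cn$ with every constant $c$.

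A separate line of work seeks polynomials that vanish on all non-rigid matrices (Kumar, Lokam, Patankar and Sarma, 2014; Gesmundo, Hauenstein, Ikenmeyer and Landsberg, 2016; Kumar and Volk, 2021). Such polynomials also vanish on limits of non-rigid matrices, so they certify a stronger property, called *border rigidity*. Gesmundo et al. developed this notion to attack the size problem for general circuits, but their link to circuits is Valiant's theorem, with its depth hypothesis. Recently, Tomar (2026) proved lower bounds at unbounded depth for Kronecker powers, following a lower bound for Fourier matrices that I know only through his account. Those arguments rest on one particular numerical test, and they treat both circuits with feedback and limits of non-rigid matrices. They are not used here.

Three questions arise: (i) does border rigidity by itself, however it is established, bound the size of circuits of arbitrary depth; (ii) how large is the resulting bound; and (iii) does the reduction survive feedback and nonlinear gates? It is also natural to ask (iv) how far border rigidity is from ordinary rigidity.

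This paper answers (i) affirmatively over every field. For (ii), it shows that border rigidity at rank $r$ against $d$ changes per row forces more than $r\log_3d$ gates. The construction deletes no edges. It adds to each gate a wire of infinitesimal weight from a much later gate, after which each equation of the circuit can be solved for that later gate. Solving a Hessenberg system in this way is classical: it is Hyman's method (Wilkinson, 1965) and the marching method (Bank and Rose, 1977), and Asplund (1959) described the resulting low-rank structure of the inverse. Infinitesimal weights are familiar from approximate bilinear algorithms (Bini, 1980). The contribution here is to create the Hessenberg structure by a perturbation, at a distance that makes the remainder sparse.

Section 2 presents the construction and the size bound. Section 3 examines the role of the limit and addresses (iv). Section 4 reduces depth while keeping the size linear. Sections 5 and 6 address (iii). Sections 7 and 8 give an illustration and an application to algebraic certificates, and Section 9 discusses what remains open. The supplement contains the proofs.

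## 2. Border rigidity

### 2.1 Notation and the circuit model

Let $\mathbb F$ be a field with algebraic closure $\overline{\mathbb F}$. A *linear circuit* has inputs $x_1,\ldots,x_n$ and gates $z_1,\ldots,z_s$, with $s\geq1$. Each gate is a linear combination of two nodes, which are inputs or earlier gates. The coefficients are arbitrary elements of $\mathbb F$. Each of the outputs $y_1,\ldots,y_m$ is one of the nodes. The *size* is $s$, and the *depth* is the length of a longest path. A circuit with unbounded fan-in and $e$ edges can be rewritten with at most $e$ gates.

In matrix form, the circuit and the matrix $M$ that it computes are

$$
Pz=Bx,\qquad y=Cz+Dx,\qquad M=CP^{-1}B+D. \tag{1}
$$

Here $P$ is lower triangular with unit diagonal. Each row of $(P,B)$ has at most three nonzero entries, and each row of $(C,D)$ has one. Nothing else is assumed about the graph.

### 2.2 The border rigidity condition

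Let $\mathcal N(r,d)$ be the set of $m\times n$ matrices $L+S$ over $\overline{\mathbb F}$ such that $\operatorname{rank}L\le r$ and each row of $S$ has at most $d$ nonzero entries. Let $\overline{\mathcal N}(r,d)$ be its Zariski closure.

**Definition 1.** A matrix is *$(r,d)$-rigid* if it lies outside $\mathcal N(r,d)$. It is *$(r,d)$-border rigid* if it lies outside $\overline{\mathcal N}(r,d)$.

Thus $M$ is border rigid exactly when some polynomial vanishes on $\mathcal N(r,d)$ but not at $M$. Over $\mathbb C$, this says that all matrices sufficiently near $M$ are rigid. Gesmundo et al. (2016) count the total number of changed entries. Border rigidity against $md$ changes in their sense implies $(r,d)$-border rigidity, so the results below apply to their definition too.

### 2.3 Introducing the shifted circuit

Fix an integer $w\ge1$, put $b=\lceil s/w\rceil$, and let $\varepsilon$ be an indeterminate. The *shifted circuit* adds $\varepsilon z_{i+b}$ to gate $i$ whenever $i+b\le s$. If $J$ is the $s\times s$ matrix with ones in positions $(i,i+b)$ and zeros elsewhere, it computes

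$$
M(\varepsilon)=C(P-\varepsilon J)^{-1}B+D. \tag{2}
$$

**Theorem 1 (Rank and sparsity).** *Let $M$ be computed by a linear circuit with $s$ gates and any depth, over any field. For every integer $w\ge1$:*

*(a) $M(\varepsilon)$ has no pole at $0$, and $M(0)=M$;*

*(b) $M(\varepsilon)=L(\varepsilon)+S(\varepsilon)$ over $\mathbb F(\varepsilon)$, where $\operatorname{rank}L(\varepsilon)\le\lceil s/w\rceil$ and $S(\varepsilon)$ is supported on a set with at most $3^{w-1}$ positions in each row, a set that depends only on $w$ and the ordered graph of the circuit;*

*(c) $M\in\overline{\mathcal N}\big(\lceil s/w\rceil,\,3^{w-1}\big)$.*

To see the idea, suppose that gate $i$ computes $\alpha u+\alpha'v$. Its shifted equation can be rearranged as

$$
z_{i+b}=\varepsilon^{-1}\,(z_i-\alpha u-\alpha'v). \tag{3}
$$

Every gate on the right lies at least $b$ positions before $z_{i+b}$. Starting from any gate, at most $w-1$ rounds of (3) therefore lead back to the inputs and the first $b$ gates. These $b$ gates supply the low-rank part. Each round at most triples the number of terms, which bounds the sparse part. Long paths do no harm, because the recursion moves along an edge of the circuit only after jumping back $b$ positions.

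### 2.4 The size bound

**Theorem 2 (Size bound).** *Let $r,d\ge1$ be integers. If $M$ is $(r,d)$-border rigid, then every linear circuit for $M$ has more than $r\log_3d$ gates. The same bound holds for every $s$ such that $M$ lies in the Zariski closure of the matrices over $\overline{\mathbb F}$ with circuits of size $s$.*

With $r=\lfloor\rho n\rfloor$ and $d=\lfloor n^\delta\rfloor$, the bound is $(\rho\delta-o(1))\,n\log_3n$. A superlinear bound needs only $r\log d=\omega(n)$. Two choices are of particular interest. One is rank $\omega(n/\log n)$ with $d=n^\delta$, where Valiant's criterion for logarithmic depth asks for rank $\omega(n/\log\log n)$. The other is rank $\rho n$ with any $d\to\infty$, which are the parameters of his criterion for series-parallel circuits.

## 3. Sensitivity analysis for the limit

Theorem 1 concerns matrices near $M$. Over the real or complex numbers the distance can be quantified. Let $\|\cdot\|$ be the spectral norm and put $\kappa=\|P^{-1}\|$.

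**Proposition 1.** *Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$, and let $e\in\mathbb F$ satisfy $0<|e|<1/\kappa$. Then $L(e)$ and $S(e)$ are matrices over $\mathbb F$ obeying the bounds of Theorem 1(b), and*

$$
\|M-L(e)-S(e)\|\le\|B\|\,\|C\|\,\frac{\kappa^2|e|}{1-\kappa|e|}.
$$

In particular, a real matrix obeys the size bound as soon as its rigidity over $\mathbb R$ persists under all sufficiently small perturbations.

The two summands may have poles of order $w-1$. Extracting the constant term of $L(\varepsilon)$ can multiply its rank by $w$, which cancels the gain. One might hope instead for a general theorem that turns border decompositions into exact ones with a constant loss. Kumar et al. (2014) and Tanner, Thompson and Vary (2019) showed that the non-rigid matrices need not form a closed set. The next result shows that no constant loss suffices. Here changes are counted in total.

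**Proposition 2.** *For all integers $k\ge2$ and $c\ge1$, there are a square zero-one matrix $M$ and an integer $t\geq1$ such that, over every field:*

*(a) $M$ is a limit of sums of a matrix of rank one and a matrix with at most $t$ nonzero entries;*

*(b) at least $ct$ entries of $M$ must be changed to make its rank less than $k$.*

## 4. Depth reduction at linear size

The values of the first $b$ gates of the shifted circuit can themselves be found by a shallow circuit. This gives a trade-off between size and depth.

**Theorem 3 (Depth reduction).** *Let $M$ have a linear circuit with $s$ gates, and let $1\le b\le s$. The matrix $M(\varepsilon)$ in (2), formed with shift $b$, has a linear circuit over $\mathbb F(\varepsilon)$ with at most $4s+b^2$ gates and depth at most $4\lceil s/b\rceil+\lceil\log_2b\rceil$. In particular, $M$ is a limit of matrices with circuits of size at most $8s$ and depth at most $5\lceil\sqrt s\,\rceil$.*

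The new circuit has three stages.

- Trial: run (3) with the first $b$ gates set to zero, and record the residuals of the last $b$ equations.
- Correction: apply a fixed $b\times b$ matrix to the residuals, obtaining the true values of the first $b$ gates.
- Evaluation: run (3) again from these values.

Richardson and Urbanke (2001) use such a two-pass scheme to encode low-density parity-check codes. Here it shows that, for limits of linear circuits, depth beyond $O(\sqrt s)$ saves at most a constant factor in size.

## 5. Extension: circuits with feedback

Call (1) a *$k$-sparse system with $s$ states* if $P$ is any invertible $s\times s$ matrix, each row of $(P,B)$ has at most $k$ nonzero entries, and each row of $(C,D)$ has at most one. Say that its *feedback length* is at most $\beta$ if $P_{ij}=0$ whenever $j>i+\beta$. A linear circuit is a 3-sparse system with feedback length zero.

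**Theorem 4.** *Let $w\ge1$ be an integer.*

*(a) If $M$ is computed by a $k$-sparse system with $s$ states and feedback length at most $\beta$, then $M\in\overline{\mathcal N}\big(\beta+\lceil s/w\rceil,\,k^{w-1}\big)$.*

*(b) If each of $M_1,\ldots,M_w$ is computed by a $k$-sparse system with at most $s_0$ states, then $M_1\oplus\cdots\oplus M_w\in\overline{\mathcal N}\big(2s_0-1,\,k^{w-1}\big)$.*

Part (b) places no restriction on feedback. For example, take any $w$ invertible $n\times n$ matrices with at most $k-1$ nonzero entries per row. The direct sum of their inverses has order $wn$, yet in the limit it has rank below $2n$ after $k^{w-1}$ changes per row. Sharing one boundary among a chain of copies resembles spatial coupling in coding theory (Kudekar, Richardson and Urbanke, 2011).

## 6. Nonlinear circuits

Now let each gate be $z_i=f_i(u_i,v_i)$, where $f_i$ is any polynomial over $\mathbb F$ and $u_i,v_i$ are inputs or earlier gates. This includes the usual arithmetic circuits. The outputs are polynomials $y_1(x),\ldots,y_m(x)$. At logarithmic depth, Valiant's argument makes every output a function of a few inputs and a few shared auxiliary values. In the limit, the same is true at every depth.

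**Theorem 5.** *For a circuit with $s$ such gates and an integer $w\geq1$, put $b=\lceil s/w\rceil$. There are polynomials $a_1,\ldots,a_b\in\mathbb F[\varepsilon,x]$ and polynomials $g_1,\ldots,g_m$ in the variables $x,t_1,\ldots,t_b$, with coefficients in $\mathbb F[\varepsilon^{-1}]$, such that:*

*(a) each $g_j$ involves at most $3^{w-1}$ of these variables;*

*(b) $g_j(x,a_1,\ldots,a_b)\in y_j(x)+\varepsilon\,\mathbb F[\varepsilon,x]$ for every $j$;*

*(c) at every point of $\overline{\mathbb F}^{\,n}$, the Jacobian of $(y_1,\ldots,y_m)$ lies in $\overline{\mathcal N}(b,3^{w-1})$.*

By (c), one point with an $(r,d)$-border rigid Jacobian forces more than $r\log_3d$ gates. For instance, let $M(\theta)$ be a matrix depending polynomially on parameters $\theta$. It is a submatrix of the Jacobian of $(\theta,x)\mapsto M(\theta)x$. A single border rigid member of the family therefore bounds the size of every arithmetic circuit for this map.

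## 7. Illustration

The case $w=2$ can be checked by hand. Take $B=C=I$, $D=0$, and let $P$ have invertible diagonal blocks $P_1,P_2$ of equal order and lower block $Q$. Then

$$
\begin{pmatrix}P_1&-\varepsilon I\\ Q&P_2\end{pmatrix}^{-1}
=\begin{pmatrix}I\\ \varepsilon^{-1}P_1\end{pmatrix}(P_2P_1+\varepsilon Q)^{-1}\begin{pmatrix}P_2&\varepsilon I\end{pmatrix}
+\begin{pmatrix}0&0\\-\varepsilon^{-1}I&0\end{pmatrix}.
$$

The first summand has half the full rank, and the second has at most one nonzero entry per row. Their poles cancel, and the sum tends to $P^{-1}$.

Table 1 compares the reductions for $n\times n$ matrices with circuits of size $cn$. The constants $c,\rho,\delta>0$ are arbitrary.

**Table 1.** Reductions from circuit size to rank plus sparsity.

| Source | Circuits | Rank | Changes per row | Type |
|---|---|---|---|---|
| Valiant (1977) | depth $O(\log n)$ | $O(n/\log\log n)$ | $n^\delta$ | exact |
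| Valiant (1977) | series-parallel | $\rho n$ | $O(1)$ | exact |
| Golovnev et al. (2021) | all, over $\mathbb F_2$ | $cn/4$ | $16$ | exact |
| Theorem 1, $w=\lceil\delta\log_3n\rceil$ | all | $O(n/\log n)$ | $n^\delta$ | border |
| Theorem 1, $w=\lceil 2c/\rho\rceil$ | all | $\rho n$ for large $n$ | $O(1)$ | border |

## 8. Application

Many proofs of rigidity exhibit a polynomial. The untouched-minor argument (Friedman, 1993; Shokrollahi, Spielman and Stemann, 1997) shows that a product of minors vanishes on the non-rigid matrices. Kumar et al. (2014) obtain polynomials by elimination. The following corollary applies to every certificate of this kind.

**Corollary 1.** *(a) A polynomial that vanishes on $\mathcal N(r,d)$, with integers $r,d\ge1$, vanishes on every matrix having a linear circuit with at most $r\log_3d$ gates.*

*(b) If $n\times n$ matrices $M_n$ have linear circuits of size $o(n\log n)$, then $M_n\in\overline{\mathcal N}(r_n,d_n)$ for some $r_n=o(n)$ and $d_n=n^{o(1)}$.*

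By (a), the equations for border rigidity sought by Gesmundo et al. (2016) are also equations for general linear circuits. Part (b) covers every choice of weights on Schnitger's graphs, for which edge deletion gives no such conclusion. It also covers the inverse of every invertible triangular matrix with boundedly many nonzero entries per row.

Part (b) yields a dichotomy. Either no family that is rigid with Valiant's parameters has circuits of size $o(n\log n)$, or some family is rigid with those parameters although no polynomial can certify it.

## 9. Discussion

### 9.1 Reflections on Valiant's criterion

Valiant's reduction keeps the matrix fixed and pays for long paths by deleting edges. The reduction here keeps every edge and moves the matrix by an infinitesimal amount. Its cost depends only on the number of gates. For any argument that respects limits, the depth hypothesis is therefore unnecessary.

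This also changes the reading of known non-rigidity results. Walsh–Hadamard and Fourier matrices are not rigid with Valiant's parameters (Alman and Williams, 2017; Dvir and Liu, 2020). Theorem 2 still applies to them, since it turns any unbounded sparsity $d$ at linear rank into a size bound of order $n\log d$.

### 9.2 Limitations and further questions

I have not proved that a matrix with a linear-size circuit is non-rigid in the ordinary sense. Proposition 2 excludes a general conversion with constant losses, but it does not decide this question. The paper also gives no new lower bound for an explicit matrix; it gives a general criterion for one.

I do not know whether the exponential dependence on $w$ in Theorem 1 is optimal, or whether depth $O(\sqrt s)$ in Theorem 3 can be reduced. Theorem 4 says nothing useful about a single system with long feedback. Finally, the circuits of Theorem 3 divide repeatedly by $\varepsilon$, so they are not proposed as numerical algorithms.

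## Supplementary material

### S1. Two lemmas

**Lemma S1.** *Let $L,S$ be matrices over $\overline{\mathbb F}(\varepsilon)$, with $\operatorname{rank}L\le r$ and at most $d$ nonzero entries in each row of $S$. If $L+S$ has no pole at $0$, its value there lies in $\overline{\mathcal N}(r,d)$.*

*Proof.* For all but finitely many $e\in\overline{\mathbb F}$, both $L(e)$ and $S(e)$ are defined. For these $e$, the minors of $L(e)$ of order $r+1$ vanish and the support of $S(e)$ lies in that of $S$. Hence $L(e)+S(e)\in\mathcal N(r,d)$.

Let $\phi$ be a polynomial vanishing on $\mathcal N(r,d)$. The rational function $\phi(L+S)$ has infinitely many zeros, so it is zero. Evaluating at $0$ proves the claim. ∎

**Lemma S2.** *Let $P$ be an invertible $s\times s$ matrix over $\mathbb F$ with $P_{ij}=0$ for $j>i+\beta$. Let each row of $(P,B)$ have at most $k$ nonzero entries. Let $b,w\ge1$ be integers with $s\le wb$, and put $h=\min\{s,\beta+b\}$. Let $J$ have ones in positions $(i,i+h)$ and zeros elsewhere, and put $P(\varepsilon)=P-\varepsilon J$.*

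*(a) $P(\varepsilon)^{-1}$ exists, has no pole at $0$, and equals $P^{-1}$ there.*

*(b) There are an $s\times h$ matrix $U$ and an $s\times n$ matrix $T$, both over $\mathbb F[\varepsilon^{-1}]$, with the following property. For all $a\in\mathbb F(\varepsilon)^h$ and $x\in\mathbb F(\varepsilon)^n$, the vector $Ua+Tx$ is the unique $z$ whose first $h$ coordinates are $a$ and which satisfies the first $s-h$ equations of $P(\varepsilon)z=Bx$.*

*(c) Each row of $T$ is supported on at most $k^{w-1}$ positions. These can be specified from the permitted nonzero positions of $(P,B)$ alone. The entries of $U$ and $T$ have degree at most $w-1$ in $\varepsilon^{-1}$.*

*(d) $P(\varepsilon)^{-1}B=UZ+T$, where $Z$ consists of the first $h$ rows of $P(\varepsilon)^{-1}B$.*

*Proof.* The polynomial $\det P(\varepsilon)$ has the nonzero constant term $\det P$. Cramer's rule gives (a). If $h=s$, take $U=I$ and $T=0$. Assume from now on that $h=\beta+b<s$.

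For $1\le i\le s-h$, equation $i$ of $P(\varepsilon)z=Bx$ is equivalent to

$$
z_{i+h}=\varepsilon^{-1}\Big(\sum_{j\le i+\beta}P_{ij}z_j-\sum_{l}B_{il}x_l\Big). \tag{S1}
$$

Give the indices $1,\ldots,h$ level $0$, and give index $i+h$ level $\lceil i/b\rceil$. Since $s-h\le s-b\le(w-1)b$, no level exceeds $w-1$. If $i+h$ has level $\ell$, then each $j$ in (S1) satisfies

$$
j\le i+\beta\le\ell b+\beta=h+(\ell-1)b.
$$

So $j$ has level at most $\ell-1$. Thus (S1) determines all coordinates of $z$ from $a$ and $x$, uniquely and linearly, with coefficients in $\mathbb F[\varepsilon^{-1}]$. This proves (b).

For (c), I claim that a row of $T$ of level $\ell$ is supported on at most $k^\ell$ positions. Rows of level $0$ are zero. At level $\ell\ge1$, the right side of (S1) has at most $k$ terms. Each term is either one input or a coordinate of lower level, so it contributes at most $k^{\ell-1}$ positions. Taking the union of these positions proves the claim and uses no coefficient values. The same induction bounds the degree in $\varepsilon^{-1}$ by $\ell$.

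Finally, $z=P(\varepsilon)^{-1}Bx$ satisfies all the equations, and its first $h$ coordinates are $Zx$. By (b), $z=UZx+Tx$ for every $x$. This is (d). ∎

### S2. Proofs of Theorems 1, 2 and 4 and of Corollary 1

*Proof of Theorems 1 and 4(a).* Apply Lemma S2 with $b=\lceil s/w\rceil$. For Theorem 1, take $\beta=0$ and $k=3$, so that $h=b$. Put

$$
L(\varepsilon)=CUZ,\qquad S(\varepsilon)=CT+D.
$$

By parts (a) and (d) of the lemma, $L+S=CP(\varepsilon)^{-1}B+D$ has no pole at $0$ and takes the value $M$ there. The rank of $L$ is at most $h\le\beta+b$.

Each row of $(C,D)$ has at most one nonzero entry. Hence each row of $S$ is either a multiple of a row of $T$ or has at most one nonzero entry. Part (c) gives the required support, and Lemma S1 gives membership in the closure. ∎

*Proof of Theorem 2.* Put $w=1+\lfloor\log_3d\rfloor$, so that $3^{w-1}\le d$ and $w>\log_3d$. Suppose that $s\le rw$. Then $\lceil s/w\rceil\le r$. By Theorem 1 over $\overline{\mathbb F}$, every matrix with a circuit of size $s$ lies in $\overline{\mathcal N}(r,d)$. That set is closed, so it also contains the closure of these matrices. A border rigid matrix thus requires $s>rw>r\log_3d$. ∎

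*Proof of Theorem 4(b).* Pad each system to exactly $s_0$ states by adding equations $z_i=0$. List the states of the $w$ systems consecutively. The result is a $k$-sparse system for the direct sum, with $ws_0$ states and feedback length at most $s_0-1$. Apply part (a). ∎

*Proof of Corollary 1.* Part (a) is the contrapositive of Theorem 2. For (b), let the size be at most $n\gamma_n$, with $1\le\gamma_n=o(\log n)$. Apply Theorem 1 with $w=\lceil(\gamma_n\log n)^{1/2}\rceil$. The rank is at most $1+n(\gamma_n/\log n)^{1/2}=o(n)$. Since $w=o(\log n)$, we also have $3^{w-1}=n^{o(1)}$. ∎

### S3. Proofs of Propositions 1 and 2

*Proof of Proposition 1.* Since $\|J\|\le1$ and $\kappa|e|<1$, the matrix $P-eJ$ is invertible and

$$
(P-eJ)^{-1}-P^{-1}=\sum_{j\ge1}(eP^{-1}J)^jP^{-1}.
$$

The right side has norm at most $\kappa^2|e|/(1-\kappa|e|)$. The matrices $U$, $T$ and $Z$ are all defined at $e$. Hence so are $L$ and $S$, and their rank and support bounds persist. Multiplying by $C$ and $B$ gives the inequality. ∎

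*Proof of Proposition 2.* Put $q=2kc$ and $t=2kq^{k-2}$. Take row groups $R_1,\ldots,R_k$ with $|R_i|=q^{k-i}$, and column groups $C_1,\ldots,C_k$ with $|C_j|=q^{j-1}$. The numbers of rows and columns are equal. Let $M$ be one on the blocks $R_i\times C_i$ and zero elsewhere.

Let $L(\varepsilon)$ equal $\varepsilon^{j-i}$ on $R_i\times C_j$. It has rank one. Let $S(\varepsilon)$ equal $-L(\varepsilon)$ on the blocks with $j<i$, and zero elsewhere. Then $L+S$ is a polynomial in $\varepsilon$ with constant term $M$. The number of nonzero entries of $S$ is

$$
\sum_{j<i}q^{k-i}q^{j-1}=\sum_{g=1}^{k-1}(k-g)\,q^{k-1-g}\le2kq^{k-2}=t.
$$

The specialization argument of Lemma S1 proves (a).

For (b), suppose that fewer than $ct=q^{k-1}$ entries are changed. Choose, independently and uniformly, one row from each $R_i$ and one column from each $C_j$. Every block with $j\ge i$ has at least $q^{k-1}$ entries. So the expected number of changed entries on or above the diagonal of the chosen $k\times k$ submatrix is less than one. For some choice there are none. That submatrix of the changed matrix is lower triangular with unit diagonal, and the rank is at least $k$. ∎

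### S4. Proof of Theorem 3

Put $w=\lceil s/b\rceil$ and apply Lemma S2 with $\beta=0$, $k=3$ and $h=b$. Let $E$ select the last $b$ coordinates, so that $EJ=0$. The vector $z(a,x)=Ua+Tx$ satisfies the first $s-b$ shifted equations. Its residual in the remaining equations is

$$
E\{Pz(a,x)-Bx\}=Ka+R(x),\qquad K=EPU,\quad R(x)=E(PT-B)x.
$$

The $b\times b$ matrix $K$ is invertible. Indeed, if $Ka=0$, then $Ua$ satisfies all equations of $P(\varepsilon)z=0$. Hence $Ua=0$, and its first $b$ coordinates give $a=0$. It follows that

$$
P(\varepsilon)^{-1}Bx=z\big(-K^{-1}R(x),\,x\big).
$$

The trial stage computes $z(0,x)$ by (S1), and then $R(x)$. It forms $s$ linear combinations of at most three available values, in at most $w$ rounds. This takes at most $2s$ gates and depth $2w$.

The correction stage multiplies by $-K^{-1}$. Balanced addition trees do this with at most $b^2$ gates and depth $\lceil\log_2b\rceil+1$.

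The evaluation stage runs (S1) again, with at most $2(s-b)$ gates and depth $2(w-1)$. Each output of $M(\varepsilon)x$ is now an available node. Adding the three stages gives the stated size and depth.

For $b=\lceil\sqrt s\,\rceil$, we have $b^2\le4s$, $w\le b$ and $\lceil\log_2b\rceil\le b$. This gives size at most $8s$ and depth at most $5b$. The circuit can be specialized at all but finitely many $e\in\overline{\mathbb F}$. As in Lemma S1, $M=M(0)$ lies in the Zariski closure of the matrices so computed. ∎

### S5. Proof of Theorem 5

Work in the ring $\mathcal R=\mathbb F[x][[\varepsilon]]$, and let $J$ be the shift by $b$. For $\eta\in\mathcal R^s$, let $\Phi(\eta)$ be the vector of gate values obtained by evaluating the circuit in order, with $\eta_i$ added at gate $i$. This is a polynomial map, so it preserves congruences modulo powers of $\varepsilon$.

The map $z\mapsto\Phi(\varepsilon Jz)$ therefore sends vectors congruent modulo $\varepsilon^j$ to vectors congruent modulo $\varepsilon^{j+1}$. Since $\mathcal R$ is $\varepsilon$-adically complete, this map has a fixed point $z^*$. Modulo $\varepsilon$, the fixed point equals $\Phi(0)$, the vector of true gate values. For $i\le s-b$ it satisfies

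$$
z^*_{i+b}=\varepsilon^{-1}\{z^*_i-f_i(u_i^*,v_i^*)\}, \tag{S2}
$$

where $u_i^*,v_i^*$ are the corresponding inputs or coordinates of $z^*$.

Attach a polynomial $G_v$ to each node $v$ as follows. Put $G_{x_l}=x_l$ for each input and $G_{z_i}=t_i$ for $i\le b$. For $i\le s-b$, put

$$
G_{z_{i+b}}=\varepsilon^{-1}\{G_{z_i}-f_i(G_{u_i},G_{v_i})\}.
$$

Use the levels of Lemma S2 with $\beta=0$, and give the inputs level $0$. The three nodes on the right have lower level than $z_{i+b}$. By induction, a polynomial of level $\ell\le w-1$ involves at most $3^\ell$ variables. Let $g_j$ be the polynomial attached to the $j$th output. This proves (a).

By (S2) and induction, $G_{z_i}(x,z_1^*,\ldots,z_b^*)=z_i^*$ for all $i$. Choose $\nu$ so that every $\varepsilon^\nu g_j$ has coefficients in $\mathbb F[\varepsilon]$. Let $a_i\in\mathbb F[\varepsilon,x]$ be the truncation of $z_i^*$ modulo $\varepsilon^{\nu+1}$. Then

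$$
g_j(x,a)-g_j(x,z_1^*,\ldots,z_b^*)\in\varepsilon\mathcal R,
$$

and so $g_j(x,a)\in y_j+\varepsilon\mathcal R$. Since $g_j(x,a)$ is a Laurent polynomial in $\varepsilon$, part (b) follows.

For (c), differentiate (b) with respect to $x$ and evaluate at a point $\xi$. The chain rule gives

$$
\frac{\partial g}{\partial x}+\frac{\partial g}{\partial t}\,\frac{\partial a}{\partial x}=\frac{\partial y}{\partial x}(\xi)+O(\varepsilon),
$$

where the derivatives of $g$ are taken at $(\xi,a(\xi))$. By (a), the first summand has at most $3^{w-1}$ nonzero entries per row. The second has rank at most $b$. Lemma S1 completes the proof. ∎
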